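\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\hol}{\mathrm{hol}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\thepart}{\Alph{part}}

\newtheorem{maintheo}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{coro}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem*{fact}{Fact}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}

\begin{document}
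\sloppy

\title{A smooth Jewett-Krieger theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For each $d\geq 4$, every non-atomic ergodic system of finite entropy is isomorphic to a uniquely ergodic minimal $C^\infty$ diffeomorphism of the torus $\TT^d$. Both hypotheses on the system are necessary. More generally, every subshift without periodic points is realised, together with all its invariant measures and no others, by a minimal $C^\infty$ diffeomorphism of $\TT^d$. The proof is an approximation scheme in which a horseshoe and a hypersurface of closed orbits carry all the invariant measures, and are rebuilt at each step.
\end{abstract}

{\small\paragraph{AMS classification} 37A05, 37C40, 37B05, 37A35.}

\section*{Introduction}

The realisation problem asks which abstract measure-preserving transformations occur in topological or smooth dynamics. In a strong form of the problem, every orbit has to be dense and to follow the statistics of the given system: the realisation has to be minimal and uniquely ergodic. What is known depends on the category.
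\begin{itemize}
\item[--] On Cantor sets, every non-atomic ergodic system has such a realisation. This is the Jewett-Krieger theorem~\cite{Jewett,Krieger}.
\item[--] For homeomorphisms of a manifold of dimension at least two, B\'eguin, Crovisier and Le~Roux~\cite{BCL} showed that an ergodic extension of a realisable system is again realisable. On the two-torus they obtained all ergodic systems having an irrational eigenvalue. They asked whether there is any obstruction at all, and proposed adding machines and Bernoulli shifts as test cases.
\item[--] For diffeomorphisms, the method of Anosov and Katok produces many examples~\cite{AnoKat,FatHer,FayKat}, but it does not start from an arbitrary prescribed system.
\end{itemize}
We solve the problem in the $C^\infty$ category on tori of dimension at least four.

\begin{maintheo}[Smooth Jewett-Krieger theorem]\label{t.JK}
Let $d\geq 4$, and let $(Y,\nu,S)$ be an invertible ergodic system on a standard Borel space. The following are equivalent:
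\begin{itemize}
\item[--] $\nu$ has no atom and the entropy $h_\nu(S)$ is finite;
\item[--] there is a uniquely ergodic minimal $C^\infty$ diffeomorphism $f$ of $\TT^d$, with invariant measure $\mu$, such that $(\TT^d,\mu,f)$ is isomorphic to $(Y,\nu,S)$.
\end{itemize}
\end{maintheo}

The construction handles any number of invariant measures at once. All our measures are Borel probability measures, and $\cP(X)$ is the simplex of invariant measures of a topological system $X$. A \emph{subshift} is a non-empty closed invariant subset of a two-sided full shift $\sigma$ on a finite alphabet. As in~\cite{BCL}, an invariant Borel set is \emph{universally full} if all invariant measures give it mass one, and a \emph{universal isomorphism} is a bi-measurable conjugacy between universally full sets.

\begin{maintheo}\label{t.subshift}
Let $d\geq 4$, and let $X$ be a subshift without periodic points. Then there exist a minimal $C^\infty$ diffeomorphism $f$ of $\TT^d$ and a universal isomorphism $e$ from $(X,\sigma)$ to $(\TT^d,f)$. Moreover $e_*$ is an affine homeomorphism between the simplices of invariant measures.
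\end{maintheo}

Theorem~\ref{t.JK} follows at once. By Krieger's theorem (\cite{Krieger}, see also~\cite{DGS}), a non-atomic ergodic system of finite entropy is isomorphic to a uniquely ergodic minimal subshift. This subshift is infinite, so theorem~\ref{t.subshift} applies. Conversely, a diffeomorphism of a compact manifold has finite entropy, and an atom would lie on a periodic orbit.

Downarowicz and Serafin~\cite[theorem 1]{DowSer} proved that every bounded, non-negative, affine, upper semi-continuous function on a metrisable Choquet simplex is the entropy function of an infinite minimal subshift. By Newhouse~\cite{Newhouse}, the entropy function of a $C^\infty$ diffeomorphism is upper semi-continuous. Together with our theorems this gives the following.

\begin{coro}
Let $d\geq 4$.
\begin{enumerate}
\item Every adding machine, and every Bernoulli shift of finite positive entropy, is isomorphic to a uniquely ergodic minimal $C^\infty$ diffeomorphism of $\TT^d$.
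\item A function on a non-empty metrisable Choquet simplex is, up to affine homeomorphism, the entropy function of a minimal $C^\infty$ diffeomorphism of $\TT^d$ if and only if it is bounded, non-negative, affine and upper semi-continuous.
\end{enumerate}
\end{coro}

The first item contains a positive answer to Herman's question~\cite[p.~141]{Katok} of whether a uniquely ergodic minimal diffeomorphism can have positive entropy. Katok had long expected a negative answer~\cite{Katok08}. Herman~\cite{Herman} found a minimal example in dimension four, and~\cite{BCL07} gives uniquely ergodic minimal homeomorphisms of positive entropy. The closest result to the second item is due to Lin and Tian~\cite{LinTian}. In every dimension $d\geq3$ they realise any such function on an isolated minimal Cantor set of a $C^\infty$ diffeomorphism, whose other ergodic measures sit at fixed points. In theorem~\ref{t.subshift} the minimal set is the whole manifold.

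There is little room to strengthen theorem~\ref{t.JK}. The measure $\mu$ cannot always be given a smooth positive density, by the example of~\cite{OpenAI}. The statement is false for $d=2$, where positive entropy forces periodic points~\cite{Katok}. We do not know whether it holds for $d=3$, and we do not treat manifolds other than tori.

Several ingredients of the proof come from elsewhere. The general scheme of successive perturbations, each one small with respect to wild coordinates built before, is that of~\cite{AnoKat}. Confining recurrence by a drift which vanishes on a prescribed set, and cancelling a twist by an opposite one, go back to Wilson~\cite{Wilson}; such a drift is applied to subshifts of a horseshoe in~\cite{LinTian}. Destroying hyperbolicity by exchanging the stable and unstable directions is a classical device (see for instance~\cite{Bochi}). Finally, lemma~\ref{l.plug} is a version for flows of the theorem of Berger, Gourmelon and Helfter~\cite{BGH}, and we follow their proof. The new point is an inductive step which reproduces its own hypotheses while controlling every invariant measure.

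\paragraph{Organisation of the paper}
In the next section we state the inductive step and deduce theorem~\ref{t.subshift} from it. Part~\ref{A} contains two tools. Part~\ref{B} proves the inductive step.

\section*{From the inductive step to the realisation of subshifts}

We fix $d\geq4$ and write $\TT=\RR/\ZZ$. Vector fields and diffeomorphisms are $C^\infty$, and the spaces they form carry the $C^\infty$ topology. The group of diffeomorphisms isotopic to the identity is denoted by $\Diff_0$.

We work with flows on the torus $W=\TT^{d+1}$. Write its points as $(z,u,t,\theta)\in\TT^{d-2}\times\TT\times\TT\times\TT$, and put
$$\ell=4t+u:W\to\TT,\qquad M=\ell^{-1}(0)\simeq\TT^d.$$
The map $\ell$ is fixed once and for all, whereas the coordinates on $W$ will keep changing. A vector field $\xi$ is \emph{positive} if $d\ell(\xi)>0$. It then has a first return map $f_\xi\in\Diff(M)$. We identify $\xi$ with the \emph{normalised} field $\xi/d\ell(\xi)$, which has the same return map. The normalised fields form a completely metrisable space $\cX$.

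We fix a Riemannian metric of diameter at most $1$ on $W$. The distance between two measures is the supremum of the difference of their integrals over $1$-Lipschitz functions. It defines the weak topology, and neighbourhoods of a given radius of convex sets are convex.

\subsection*{Scaffolds}

Let $Q=[-1,1]^2$. An \emph{affine system} over a finite alphabet $\cA$ is a family of maps
$$g_a(p_1,p_2)=\big(\lambda(p_1-c_a),\ \lambda^{-1}p_2+c'_a\big),\qquad a\in\cA,$$
with $\lambda>1$ and $|c_a|,|c'_a|<1-\lambda^{-1}$, such that the vertical strips $V_a=Q\cap g_a^{-1}(Q)$ are pairwise disjoint, and so are the horizontal strips $g_a(V_a)$. Each sequence $\ba=(a_i)\in\cA^\ZZ$ is the itinerary of a unique point $p(\ba)\in V_{a_0}$, and $g_{a_0}(p(\ba))=p(\sigma\ba)$. For a word $w=a_0\dots a_{N-1}$ we put $g_w=g_{a_{N-1}}\circ\dots\circ g_{a_0}$, and $w^\infty$ is the corresponding periodic sequence. We denote by $J(p_1,p_2)=(-p_2,p_1)$ the quarter turn.

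\begin{defi}
Let $H=\TT^{d-1}\times\TT$, with last coordinate $t$. A \emph{scaffold} over $\cA$ is a positive vector field $\xi$, together with a diffeomorphism $W\simeq H\times\TT$ under which $\xi$ is, up to a positive factor,
$$\zeta_\theta(x)+v(x,\theta)\,\partial_\theta,\qquad (x,\theta)\in H\times\TT.$$
Here $v\geq0$, each $\zeta_\theta$ is a vector field on $H$ with $dt(\zeta_\theta)=1$, and the following conditions hold.
\begin{itemize}
\item[(S1)] For $\theta$ near $0$ one has $\zeta_\theta=\zeta_0$. The return map of $\zeta_0$ to $\{t=0\}$ is smoothly conjugate to a translation of finite order.
\item[(S2)] Let $G$ be the return map of $\zeta:=\zeta_{1/2}$ to $\{t=0\}$. We are given three charts of $\{t=0\}$ with disjoint images.
\begin{itemize}
\item The first one, the \emph{box}, is defined near $Q\times D$, where $D$ is a closed ball centred at $0$ in $\RR^{d-3}$. In this chart $G=g_a\times\Id$ near each $V_a\times D$, for some affine system over $\cA$.
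\item The other two are defined on balls centred at $0$ in $\RR^2\times\RR^{d-3}$. In these charts $G=J\times\Id$.
\end{itemize}
The \emph{horseshoe} $\Lambda\subset H$ is the union of the $\zeta$-orbits of the points $(p(\ba),0)$. The \emph{elliptic orbits} $\gamma_1,\gamma_2$ are the $\zeta$-orbits of the centres of the two balls. We put $K=\Lambda\cup\gamma_1\cup\gamma_2$, and require that $\zeta_\theta(x)=\zeta(x)$ for $(x,\theta)$ near $K\times\{1/2\}$.
\item[(S3)] Let $[a]$ be the homology class of the closed $\zeta$-orbit through $(p(a^\infty),0)$. Then $[\gamma_1]=[\gamma_2]$, and this class and all the classes $[a]$ lie on one affine line of $H_1(H,\RR)$.
\item[(S4)] The zero set of $v$ is the union of $S:=H\times\{0\}$ and $K\times\{1/2\}$, and all the derivatives of $v$ vanish there.
\end{itemize}
\end{defi}

We identify $Q$ with $Q\times\{0\}$, and we view $Q$ and $K$ as subsets of $W$ lying in the level $\theta=1/2$. Recall that every closed set is the zero set of a smooth non-negative function which is flat on it and as small as we wish: add up bump functions with rapidly decreasing coefficients.

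The sets $K$ and $S$ are invariant, and $\theta\in(0,1)$ increases strictly along every other orbit. Hence \emph{every $f_\xi$-invariant measure is carried by $K\cup S$, and the closure of every orbit contains an orbit of $K\cup S$.}

Let us describe $f_\xi$ on the horseshoe. The \emph{length} $|a|$ of a letter is the positive integer $\int_{[a]}d\ell$. The length of a word is the sum of the lengths of its letters. Choose a real lift $\tilde\ell$ of $\ell$ on $Q$; we regard it as part of the scaffold. For $p\in V_a$, the integral of $d\ell$ along the $\zeta$-orbit from $p$ to $g_a(p)$ equals $|a|+\tilde\ell(g_a(p))-\tilde\ell(p)$, because the difference is a continuous integer-valued function which vanishes at $p(a^\infty)$. So, if $(\psi^s)$ is the normalised flow, the map
$$\pi(\ba,s)=\psi^{s-\tilde\ell(p(\ba))}(p(\ba))$$
satisfies $\ell(\pi(\ba,s))=s \bmod 1$ and $\pi(\ba,s+|a_0|)=\pi(\sigma\ba,s)$. It therefore conjugates the map $s\mapsto s+1$ on the \emph{tower}
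$$\cT=(\cA^\ZZ\times\ZZ)\,/\,\big((\ba,s+|a_0|)\sim(\sigma\ba,s)\big)$$
to the restriction of $f_\xi$ to $\Lambda\cap M$.

\subsection*{The inductive step}

The objects attached to a second scaffold $\xi'$ carry a prime. If $\bw=(w_i)_{i\in\ZZ}$ is a sequence of words, $\overline\bw$ denotes their concatenation, with $w_0$ starting at position $0$.

\begin{prop}[Inductive step]
Suppose we have
\begin{itemize}
\item[--] a scaffold $\xi$ over $\cA$, and three distinct letters $\alpha_0,\alpha_1,\alpha_2\in\cA$;
\item[--] a neighbourhood $\cU$ of $\xi$ in $\cX$, a number $\eps>0$, and finitely many non-empty open sets $B_j\subset W$.
\end{itemize}
Then there are integers $m\geq1$, $C$ and $N_0$ with the following property. Let $N\geq N_0$. Let $\cA'$ be a non-empty set of words of $N$ letters which begin and end with $\alpha_0^m$. Let $w^{(1)},w^{(2)}$ be two words of $N$ letters, anagrams of each other, such that $w^{(i)}$ begins and ends with $\alpha_i^m$. Then there is a scaffold $\xi'\in\cU$ over the alphabet $\cA'$ such that:
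\begin{enumerate}
\item $|w|'=|w|+C$ for every $w\in\cA'$;
\item $\dist(\pi'(\bw,s),\pi(\overline\bw,s))<\eps$ for $\bw\in(\cA')^\ZZ$ and $\max|\tilde\ell|\leq s\leq|w_0|-\max|\tilde\ell|$;
\item the $f_{\xi'}$-invariant measure on $\gamma'_i\cap M$ is $\eps$-close to the $f_\xi$-invariant measure on the periodic orbit of $\pi((w^{(i)})^\infty,0)$, for $i=1,2$;
\item every $f_{\xi'}$-invariant measure carried by $S'$ is $\eps$-close to an $f_\xi$-invariant measure carried by $K$;
\item every orbit of $S'$ meets every $B_j$, and every orbit of $K'$ meets $S$.
\end{enumerate}
\end{prop}

\subsection*{Proof of theorem~\ref{t.subshift} (assuming the inductive step)}

We use the following standard form of Krieger's marker lemma.

\begin{fact}
Let $n\geq1$. A subshift without periodic points has a clopen subset which meets every orbit and whose return times belong to $\{n,n+1\}$.
\end{fact}

\begin{proof}
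Cover the subshift by finitely many clopen sets, each disjoint from its first $n^2$ iterates. Go through them in order, keeping the points which are not within $n^2$ iterates, forwards or backwards, of a point kept earlier. The resulting clopen set meets every orbit, and its return times are bounded and larger than $n^2$. Every integer larger than $n^2$ is a sum of terms equal to $n$ or $n+1$, so we can subdivide the returns.
\end{proof}

Such a set cuts every sequence of the subshift, in a continuous way, into \emph{return words} of $n$ or $n+1$ letters.

A \emph{coded scaffold} is a scaffold over an alphabet $\cA=\cB\times\{-1,0,1\}$ satisfying $|(b,j)|=|(b,0)|+j$, together with a continuous equivariant injection $\iota:X\to\cT$ whose image only involves the letters $(b,0)$. It gives an embedding $e=\pi\circ\iota$ of $(X,\sigma)$ into $(M,f_\xi)$. The letters $(b,\pm1)$ are kept in reserve, to store information and to adjust lengths.

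\paragraph{The first coded scaffold.}
We use the original coordinates $(z,u,t,\theta)$. Let $\cB$ be the set of return words of $X$ for $n=4$, and let $\cA=\cB\times\{-1,0,1\}$. For $a=(b,j)$ put $\kappa_a=j$ if $b$ has four letters, and $\kappa_a=j+1$ otherwise. Choose an affine system over $\cA$, and embed the box by a small homothety in the torus $\TT^{d-1}$ with coordinates $(z,u)$. Choose a ball of $\TT^{d-2}$ containing the projection of the box, and two points $z_1,z_2$ outside it. We define a vector field $Z$ on $H$, vanishing near $t=0$ and $t=1/2$.
\begin{itemize}
\item[--] For $0\leq t\leq1/2$ we put $Z=h(t)\kappa(z)\partial_u$, where $0\leq h\leq3$ and $\int h=1$. The function $\kappa:\TT^{d-2}\to[-1,2]$ equals $\kappa_a$ near the projection of $V_a\times D$, and vanishes near $z_1,z_2$.
\item[--] For $1/2\leq t\leq1$ the field $Z$ generates an isotopy of $\TT^{d-2}$, independent of $u$, supported in the chosen ball and in small balls around $z_1,z_2$. It ends with $g_a\times\Id$ near the projection of each $V_a\times D$, and it performs a quarter turn about each $z_i$.
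\end{itemize}
Let $\zeta_\theta=\partial_t+\chi(\theta)Z$, where $\chi:\TT\to[0,1]$ equals $0$ near $0$ and $1$ near $1/2$. Choose $v$ as in (S4). The field is positive since $d\ell(\zeta_\theta)\geq4-3$. We have $[a]=(0,\kappa_a,1)$ and $[\gamma_i]=(0,0,1)$, so (S3) holds and $|a|=4+\kappa_a$. Cutting into return words provides $\iota$.

\paragraph{From one coded scaffold to the next.}

\begin{lemma}\label{l.coding}
Let $(\xi,\iota)$ be a coded scaffold, and let $\cU,\eps,(B_j)$ be as in the proposition. There is a coded scaffold $(\xi',\iota')$ with $\xi'\in\cU$ which satisfies items 4 and 5 of the proposition, and such that:
\begin{itemize}
\item[(a)] $\dist(e',e)<\eps$ outside a clopen set whose measure is less than $\eps$ for every $\mu\in\cP(X)$;
\item[(b)] every $f_{\xi'}$-invariant measure carried by $K'$ is $\eps$-close to $e_*\cP(X)$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose any three distinct letters, and apply the proposition with $\eps/10$ to get $m$ and $C$. Below $N$ is large, and ``bounded'' means bounded independently of $N$.

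The sequences $\ba$ with $(\ba,0)\in\iota(X)$ form a subshift $Y$ without periodic points. Let $\cB'$ be its set of return words for $n=N-2m$. Write each $b\in\cB'$ as $b^-b^+$, where $b^-$ has $n$ letters and $b^+$ is empty or is a letter. To each possible pair $(b^+,j)$, with $j\in\{-1,0,1\}$, assign a sequence in $\{-1,0,1\}^{n_0}$ whose sum is
$$|b^+|+j-2m|\alpha_0|-C,$$
in such a way that distinct pairs get distinct sequences. This can be done with $n_0$ independent of $N$. In the word $\alpha_0^m\,b^-\alpha_0^m$, replace the second coordinates of the last $n_0$ letters of $b^-$, which are all zero, by this sequence. Call the result $w(b,j)$. It has $N$ letters, it determines $(b,j)$, and
$$|w(b,j)|+C=|b|+j.$$
Let $\cA'\simeq\cB'\times\{-1,0,1\}$ be the set of these words. Take a word $b_*$ of $N-4m$ letters occurring in $Y$, and put
$$w^{(1)}=\alpha_1^m\alpha_2^{2m}\,b_*\,\alpha_1^m,\qquad w^{(2)}=\alpha_2^m\alpha_1^{2m}\,b_*\,\alpha_2^m.$$
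The proposition gives a scaffold $\xi'$, in which $|w(b,j)|'=|b|+j$.

Suppose that $\bw\in(\cA')^\ZZ$ has $w_0=w(b,j)$, and that $\ba\in Y$ shows the word $b$ from position $0$. The sequences $\sigma^m\overline\bw$ and $\ba$ agree on the first $n-n_0$ positions. By item 2 and the uniform continuity of $\pi$ on $\cT$, there is a bounded $L$ such that
\begin{equation}\label{e.shadow}
\dist\big(\pi'(\bw,s+m|\alpha_0|),\ \pi(\ba,s)\big)<\eps/5\qquad\text{for all integers } L\leq s<|b|-L.
\end{equation}

For $x\in X$, write $\iota(x)=(\ba,s)$, where $\ba$ is cut into the return words $(b_i)_{i\in\ZZ}$, the word $b_0$ starts at position $0$, and $0\leq s<|b_0|$. Put
$$\iota'(x)=\big((w(b_i,0))_{i\in\ZZ},\ s+m|\alpha_0|\big)\in\cT'.$$
This map is continuous and injective, and it is equivariant since $|w(b,0)|'=|b|$. The clopen set where $s<L$ or $s\geq|b_0|-L$ has measure at most $2L/n$ for every invariant measure. So \eqref{e.shadow} gives (a).

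The empirical measures of long orbit segments of $X$ are uniformly close to $\cP(X)$. By \eqref{e.shadow}, for large $N$, the empirical measure of every segment $\pi'(\bw,s)$, $0\leq s<|w_0|'$, is therefore $\eps/2$-close to the convex set $e_*\cP(X)$. Every orbit of $\Lambda'\cap M$ is a concatenation of such segments, so the ergodic theorem gives (b) for measures carried by $\Lambda'$. The words $w^{(i)}$ differ from a word of $Y$ by boundedly many letters at their ends, so item 3 gives (b) for the $\gamma'_i$. Convexity completes the proof.
\end{proof}

\paragraph{The sequence of scaffolds.}
Let $(B_j)_{j\geq0}$ be a basis of non-empty open sets of $W$. We start from the first coded scaffold $\xi_0$. Given $\xi_n$, with embedding $e_n$, return map $f_n$ and invariant sets $K_n,S_n$, we obtain $\xi_{n+1}$ by applying lemma~\ref{l.coding} to $B_0,\dots,B_n$, a number $\eps_n$ and an open neighbourhood $\cU_n$ of $\xi_n$. We require $\eps_n\leq\eps_{n-1}/2$, and
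\begin{equation}\label{e.sep}
\dist(e_n(x),e_n(x'))>4\eps_n\quad\text{whenever}\quad\dist(x,x')\geq2^{-n},
\end{equation}
for some fixed metric on $X$. The set $\cU_n$ has diameter at most $2^{-n}$ for a complete metric on $\cX$, and its closure lies in $\cU_{n-1}$. We take it so small that, for every $\xi\in\cU_n$:
\begin{itemize}
\item[(i)] every $f_\xi$-invariant measure is $\eps_n$-close to an $f_n$-invariant measure;
\item[(ii)] every $\xi$-orbit which meets $S_n$ meets each $B_j$ with $j\leq n-1$;
\item[(iii)] every $\xi$-orbit meets each $B_j$ with $j\leq n-2$.
\end{itemize}
Condition (i) holds near $\xi_n$, because limits of invariant measures are invariant. Conditions (ii) and (iii) are open by compactness, so it suffices to check them for $\xi_n$. Condition (ii) is item 5. By the same item, the orbits of $K_n$ meet $S_{n-1}$; as $\xi_n\in\cU_{n-1}$, they meet $B_j$ for $j\leq n-2$. Every orbit accumulates on an orbit of $K_n\cup S_n$, and (iii) follows.

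\paragraph{The limit.}
The fields $\xi_n$ converge to a field $\xi$ which belongs to every $\cU_n$. By (iii) its flow is minimal. Hence $f=f_\xi=\lim f_n$ is a minimal diffeomorphism of $M$.

Let $E_n$ be the exceptional set given by (a) at step $n$. Let $X_0$ be the set of points each of whose iterates belongs to only finitely many $E_n$. It is universally full, by the Borel-Cantelli lemma. On $X_0$ the maps $e_n$ converge to a Borel map $e$ with $f\circ e=e\circ\sigma$. For $x\in X_0$ and $n$ large we have $\dist(e(x),e_n(x))\leq2\eps_n$, so $e$ is injective by \eqref{e.sep}. Thus $e(X_0)$ is a Borel set and $e$ is bi-measurable~\cite[15.2]{Kechris}.

By (a), the distance between $e_*\mu$ and $(e_n)_*\mu$ is at most $4\eps_n$ for all $\mu\in\cP(X)$. So the affine injection $e_*$ is continuous, and its image is compact. Now take any $f$-invariant measure. By (i) it is $\eps_n$-close to a convex combination of two $f_n$-invariant measures, carried by $K_n$ and $S_n$ respectively. By (b) and item 4, the first is $\eps_{n-1}$-close to $(e_{n-1})_*\cP(X)$, and the second is $(\eps_{n-1}+\eps_{n-2})$-close to $(e_{n-2})_*\cP(X)$. Letting $n\to\infty$, we see that our measure belongs to $e_*\cP(X)$. Hence $e_*$ is onto and $e(X_0)$ is universally full. This proves theorem~\ref{t.subshift}.

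\part{Holonomies and normal form}\label{A}

The inductive step needs one tool for each of the two invariant sets of a scaffold. Near $S$, a small perturbation can produce any holonomy. Near $K$, the flow has a first integral which extends to a fibration of $H$.

\section{Prescribing the holonomy}

If a vector field is positively transverse to the levels of $\theta$, its \emph{holonomy} between two levels is the diffeomorphism of $H$ obtained by following the orbits. It belongs to $\Diff_0(H)$.

\begin{lemma}[after Berger, Gourmelon and Helfter]\label{l.plug}
Let $\zeta_0$ be as in (S1), let $r>0$, and let $\mathcal N$ be an open neighbourhood of $\zeta_0$ among the vector fields on $H\times[-r,r]$. For every small enough $\delta>0$ and every $k_*\in\Diff_0(H)$, there exist a positive function $\nu(\theta)$, an open neighbourhood $\cV$ of $k_*$, and a continuous family of fields
$$\zeta_0+Y_k+\nu(\theta)\partial_\theta\in\mathcal N,\qquad k\in\cV,$$
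with $d\theta(Y_k)=0$, which equal $\zeta_0+\delta\partial_\theta$ near the boundary and have holonomy $k$ from $\theta=-r$ to $\theta=r$.
\end{lemma}

\begin{proof}
By (S1) the field $\zeta_0$ is conjugate to a constant field with rational direction. After a change of coordinates and of the unit of time, we may assume that $H=\TT^{d-1}\times\TT$ has coordinates $(x,s)$ and that $\zeta_0=\partial_s$.

\paragraph{Approximate holonomies.}
Let $Y$ be a compactly supported field on $H\times\RR$ with $d\theta(Y)=0$. For $\delta>0$, let $\hol_\delta(Y)$ be the holonomy of $\partial_s+\delta\partial_\theta+Y$ across the support of $Y$, read in the moving coordinates $(x,s-\theta/\delta)$. In these coordinates $\partial_s+\delta\partial_\theta$ becomes $\delta\partial_\theta$. So, if $A$ is a field on $H$ and $\chi$ is a bump function with integral $1$,
\begin{equation}\label{e.hol}
Y=\delta\chi(\theta)\,A(x,s-\theta/\delta)\qquad\text{gives}\qquad\hol_\delta(Y)=\exp(A).
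\end{equation}
For fixed $\chi$ and $\delta\leq1$, the $C^n$ norm of this $Y$ is $O(\delta^{1-n}\|A\|_{C^n})$. It is $O(\delta\|A\|_{C^n})$ if $A$ does not depend on $s$.

Let $\cG$ be the set of $k\in\Diff_0(H)$ with the following property: for every open interval $I$ there are fields $Y^\delta$ as above, supported in $H\times I$, such that $Y^\delta\to0$ and $\hol_\delta(Y^\delta)\to k$ as $\delta\to0$. The set $\cG$ is closed, by a diagonal argument. It is stable under composition, since we may use two disjoint subintervals of $I$. The product formulas for the flows of a sum and of a bracket converge in the $C^\infty$ topology. Hence
$$\fg=\{A:\ \exp(\tau A)\in\cG\text{ for all }\tau\in\RR\}$$
is a closed Lie algebra of vector fields on $H$. By \eqref{e.hol} it contains the fields which do not depend on $s$.

\paragraph{The algebra $\fg$ contains all vector fields.}
Fix a smooth function $h(s)$ and an index $i$. Put
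$$A=\tfrac1{2\pi}\sin(2\pi x_i)\,\partial_{x_i},\qquad B=h(s)\,(1-\cos(2\pi x_i))\,\partial_{x_i}.$$
Then $[A,B]=B$, so that
$$\exp(\tau B)=\exp(-TA)\circ\exp(\tau e^{-T}B)\circ\exp(TA)$$
for all $T$. Take $T=\delta^{-1/2}$, and realise the three factors by \eqref{e.hol} in three successive subintervals. The three fields tend to $0$ with $\delta$, because $\delta T\to0$ and $\delta^{1-n}e^{-T}\to0$ for every $n$. Thus $B\in\fg$.

The fields $E$ on $\TT^{d-1}$ such that $h(s)E\in\fg$ form a closed ideal in the Lie algebra of all fields on $\TT^{d-1}$. This ideal contains $(1-\cos(2\pi x_i))\partial_{x_i}$. Bracketing twice with $\partial_{x_i}$, we see that it contains $\cos(2\pi x_i)\partial_{x_i}$, and therefore $\partial_{x_i}$. Every non-constant trigonometric monomial field is a bracket with some $\partial_{x_i}$. So the ideal contains all fields on $\TT^{d-1}$.

Next, for any function $g(x)$,
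$$[hE,\ g\,\partial_s]=h\,(Eg)\,\partial_s-g\,h'E,$$
whence $h\,(Eg)\,\partial_s\in\fg$. Every function of $x$ is a sum of two functions $Eg$, with $g=\sin(2\pi x_1)$ and $g=\cos(2\pi x_1)$. By Fourier expansion in $s$, the algebra $\fg$ contains all fields on $H$. An element of $\Diff_0(H)$ is the time-one map of a time-dependent field, hence a limit of products of exponentials. Therefore $\cG=\Diff_0(H)$.

\paragraph{Exact holonomies.}
Let $\chi:[-r,r]\to[0,1]$ vanish for $|\theta|\leq r/3$ and equal $1$ for $|\theta|\geq2r/3$. For $0\leq\delta'\leq\delta$ put $\nu=\delta'+(\delta-\delta')\chi$. Take $\delta$ so small that all the fields $\partial_s+\nu\partial_\theta$ lie in $\mathcal N$.

If $\delta'>0$ and $Y$ is supported in $\{|\theta|<r/3\}$, the holonomy of $\partial_s+Y+\nu\partial_\theta$ is $\rho'\circ\hol_{\delta'}(Y)\circ\rho$, where $\rho,\rho'$ are translations in $s$ depending only on $\delta'$. Along some sequence $\delta'\to0$ they converge to translations $\rho_\infty,\rho'_\infty$. Since $(\rho'_\infty)^{-1}k_*\rho_\infty^{-1}\in\cG$, we can let $Y$ tend to $0$ along this sequence while the holonomy tends to $k_*$.

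In the zone $2r/3<\theta<r$ the field is $\partial_s+\delta\partial_\theta$, whatever $\delta'$. A diffeomorphism $g$ close to the identity is joined to it by the straight-line isotopy. Inserting the generator of this isotopy into that zone, in moving coordinates, composes the holonomy with $g$. The inserted field depends continuously on $g$, vanishes for $g=\Id$, and does not depend on $\delta'$. So, once $\delta'$ is fixed far enough in the sequence, we reach every holonomy near $k_*$ within $\mathcal N$.
\end{proof}

\section{Normal form near the horseshoe and the elliptic orbits}

Put $F=\TT^{d-2}$. For $z_i\in F$, let $\Omega_i$ be the field, defined near $z_i$, which rotates the first two coordinates about $z_i$ with unit angular speed. The next lemma is where the assumption $d\geq4$ is essential.

\begin{lemma}\label{l.normal}
For every scaffold there are global coordinates $(z,u,t)\in F\times\TT\times\TT$ on $H$ with the following properties.
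\begin{itemize}
\item[(N1)] The box is embedded in $\{t=0\}$ by a small homothety centred at $(z,u)=(0,0)$. The horseshoe lies in $\{u=0\}$. Near it, $\zeta$ has no $u$-component and does not depend on $u$.
\item[(N2)] One has $\gamma_i=\{z=z_i,\,u=1/2\}$, and $\zeta=\partial_t+\omega_i\Omega_i$ near $\gamma_i$, with $\omega_1>1$ and $\omega_2<-1$. The vector $z_2-z_1$ is Diophantine.
\end{itemize}
\end{lemma}

\begin{proof}
The field $\zeta$ is the suspension of $G$. If $Z$ is a $1$-periodic time-dependent field on $\TT^{d-1}$ whose time-one map is smoothly conjugate to $G$, then $\partial_t+Z$ is conjugate to $\zeta$. So we may conjugate $G$, and choose the isotopy from $\Id$ to $G$ freely.

Let $(G_t)$ be the isotopy defined by $\zeta$. The points $p(a^\infty)$ and the two centres describe loops in $\TT^{d-1}$. By (S3), their classes in $\ZZ^{d-1}$ lie on an affine line, and the two centres have the same class $b$. Compose $G_t$ with the translation by $-tb$. The centres now have class zero, and all the classes lie on a line through the origin. After conjugating by an element of $\mathrm{SL}(d-1,\ZZ)$, they all have zero $u$-component.

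Reversing the last coordinate of a chart if necessary, we may assume that the three charts preserve orientation. Choose $z_1,z_2$ with Diophantine difference. By the disc theorem, after a conjugacy in $\Diff_0(\TT^{d-1})$, the charts are small homotheties centred at $(0,0)$, $(z_1,1/2)$ and $(z_2,1/2)$.

Let $\Delta$ be a disjoint union of smooth closed balls, namely a thin convex neighbourhood of each $V_a\times D$ and a round ball about each centre. Let $n$ be their number. Consider isotopies $(G'_t)$ starting from $\Id$, generated by a periodic field $Z'$ of the following form.
\begin{itemize}
\item[--] For $|u|\leq1/8$, the field $Z'$ generates $\Gamma_t\times\Id$, where $(\Gamma_t)$ is an isotopy of $F$, stationary near $t=0,1$.
\item[--] Near the two round balls, $Z'=\omega_i\Omega_i$ with $\omega_i\in\frac\pi2+2\pi\ZZ$.
\end{itemize}
By the disc theorem in $F$, we can arrange that $G'_1=G$ on $\Delta$. Then $G_t|_\Delta$ and $G'_t|_\Delta$ are two paths with the same ends in the space of orientation-preserving embeddings of $\Delta$ in $\TT^{d-1}$.

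Take the value and the derivative of an embedding at the marked fixed point of each ball. This is a weak homotopy equivalence to the space of $n$-tuples of distinct points equipped with positive frames. As $d-1\geq3$, the fundamental group is $(\ZZ^{d-1}\times\ZZ/2\ZZ)^n$. Our two paths differ by an element of this group, which we can kill one factor at a time.
\begin{itemize}
\item[--] For a round ball, the component in $\ZZ^{d-1}$ is zero. Adding $\pm2\pi$ to $\omega_i$ changes the component in $\ZZ/2\ZZ$. So a suitable choice of $\omega_1\in\{\frac\pi2,\frac{5\pi}2\}$ and $\omega_2\in\{-\frac{3\pi}2,-\frac{7\pi}2\}$ makes it vanish.
\item[--] For any other ball, the component lies in $\ZZ^{d-2}\times\ZZ/2\ZZ$, since neither path winds in the direction $u$. We cancel it by starting $(\Gamma_t)$ with an isotopy which shrinks the projection of the ball, moves it along a loop of $F$ avoiding the other projections, gives it a full turn if needed, and restores it. This is possible because $\dim F\geq2$.
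\end{itemize}
Now the loop $(G'_t)^{-1}G_t|_\Delta$ is null-homotopic. Restriction from diffeomorphisms to embeddings is a fibration~\cite{Palais}. Hence there is an isotopy $(E_t)$ from $\Id$ to $(G'_1)^{-1}G$ which fixes $\Delta$ pointwise; we take it stationary near $t=0,1$. The isotopy $G'_tE_t$ joins $\Id$ to $G$. Its generator is periodic and coincides with $Z'$ near $K$. This gives (N1) and (N2).
\end{proof}

\part{The inductive step}\label{B}

\section{Strategy}

We let the orbits leak through $K$ and $S$, so that $\theta$ increases everywhere, and we study the return map to a level of $\theta$. We slow the leak down near $K$, so that the orbits which follow $K$ do so for $N$ additional turns. The size of this perturbation is bounded independently of $N$. The return map takes the form $k\circ P$. The map $P$ records the effect of slowing down, and it preserves the coordinate $u$ of lemma~\ref{l.normal}. The map $k$ is prescribed beforehand by lemma~\ref{l.plug}, and we make it preserve $u$ as well.

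Thus $u$ gives a first integral of the new flow, and it becomes the next $\theta$. In the level $u=0$ we find the new horseshoe and, by means of quarter turns, the new elliptic orbits. The level $u=1/2$ passes by the old elliptic orbits. Their twists cancel, and this level becomes the new $S$. We need to know nothing about the other orbits, since the new drift makes them wander.

\section{Proof of the proposition}

We write $\xi=\zeta_\theta+v\partial_\theta$, and we do not normalise the fields constructed below. The flow of $\zeta$ is denoted by $(\varphi^s)$.

\subsection*{Step I: preparation}

\paragraph{I.a. Choice of the coordinates.---}
Take the coordinates of lemma~\ref{l.normal}. Choose disjoint open neighbourhoods $U_0\subset\{|u|<1/8\}$ of $\Lambda$ and $U_1,U_2\subset\{|u-1/2|<1/8\}$ of $\gamma_1,\gamma_2$, on which the normal forms hold. Let $U$ be their union. We may assume that $\zeta_\theta=\zeta$ on $U$ for $\theta$ in an open interval $I_*$ around $1/2$. Then $u$ is a first integral of $\xi$ in $U\times I_*$.

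Suppose an orbit outside $S$ does not meet $(H\setminus K)\times\{1/2\}$. Then $\theta$ is monotone along it and does not cross the value $1/2$. By (S4) the orbit tends to $K$ in positive or negative time, so it eventually lies in the hypersurface $\{u\in\{0,1/2\}\}$. These orbits are contained in the images of that hypersurface under the integer times of the flow, and so they fill a set of zero volume. Hence, for each $j$, there is $x_j\in H\setminus K$ such that the orbit of $(x_j,1/2)$ meets $B_j$.

The manifold $H\setminus K$ is connected, because $K$ consists of proper closed subsets of two levels of $u$. So a diffeomorphism with compact support in $H\setminus K$ sends all the $x_j$ into $\{u=1/2\}$. We compose the coordinates with it and shrink $U$. From now on $u(x_j)=1/2$, and we use (N1) and (N2) only inside $U$.

The levels of $u$ are copies of the torus $\Sigma=F\times\TT\simeq\TT^{d-1}$, with coordinates $(z,t)$. Put $o_i=p(\alpha_i^\infty)\in\Lambda$ for $i=0,1,2$. Near $o_i$, write the points of the box as $(p,y,u)\in\RR^2\times\RR^{d-4}\times\RR$, and let $(p,y,s,u)$ stand for $\varphi^s(p,y,u)$. By (N1), these \emph{flow-box coordinates} $(p,y,s)$ form a chart of $\Sigma$ near $o_i$ which does not depend on $u$.

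\paragraph{I.b. Shrinking $\cU$.---}
We may assume that $\cU$ is open, that its normalised fields have speed at most some constant $V$, and that the following holds for all $\xi'\in\cU$.
\begin{itemize}
\item[(U1)] Every $\xi'$-orbit which meets a fixed neighbourhood $B_j^*$ of $(x_j,1/2)$ meets $B_j$.
\item[(U2)] For a fixed $\eps_1>0$, every $f_{\xi'}$-invariant measure which gives mass at least $1-\eps_1$ to the $\eps_1$-neighbourhood of $K$ is $\eps$-close to an $f_\xi$-invariant measure carried by $K$.
\end{itemize}
Indeed, if (U2) failed for arbitrarily small $\cU$ and $\eps_1$, a weak limit would give a contradiction. We fix a $C^n$ norm $\|\cdot\|$ and $\eps_2>0$ such that every field $\xi'$ with $\|\xi'-\xi\|\leq2\eps_2$ belongs to $\cU$, and such that $d\ell(\xi')$ lies between two positive constants for all these fields.

\paragraph{I.c. Cutting off the drift.---}
For small $r>0$, let $I=[\theta_-,\theta_+]=[\frac12-r,\frac12+r]$, and let $O$ be the open $r$-neighbourhood of $K$ in $H$. Using the maximum metric on $H\times\TT$, take a cut-off function which vanishes on the $r$-neighbourhood of $K\cup S$, equals $1$ outside its $2r$-neighbourhood, and has derivatives of order $i$ of size $O(r^{-i})$. Let $v_r\geq0$ be its product with $v$. Since $v$ is flat on $K\cup S$, we have $v_r\to v$ as $r\to0$.

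\begin{fact}[confinement]
If $r$ is small, the following holds for every field $\zeta_\theta+\tilde v\partial_\theta$ with $\tilde v\geq v_r$. Every orbit segment in $H\times I$ which meets $O\times I$ is contained in $U\times I$.
\end{fact}

\begin{proof}
Let $3c$ be the distance from $K$ to $H\setminus U$, and let $2r<c$. To join $O$ and $H\setminus U$, in either direction, the segment has to cross the region $c\leq\dist(x,K)\leq2c$. This takes a time bounded from below. In that region $\tilde v\geq v$, and $v$ is bounded from below for $\theta$ near $1/2$. So $\theta$ increases by an amount bounded from below independently of $r$. This exceeds $2r$ when $r$ is small.
\end{proof}

We fix $r$ so small that the fact holds and that:
\begin{itemize}
\item[--] $\|v-v_r\|<\eps_2$, $I\subset I_*$, and $\zeta_\theta=\zeta_0$ for $|\theta|\leq r$;
\item[--] $(x_j,\theta_-)$ is interior to $B_j^*$, and $O\times I$ lies in the $\eps_1$-neighbourhood of $K$ in $W$;
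\item[--] on each segment $\{x\}\times I$, both the length and the variation of $\ell$ are less than $\eps_3:=\eps/(2+2V)$.
\end{itemize}

\subsection*{Step II: a flow transverse to the levels of $\theta$}

\paragraph{II.a. The slowing function.---}
Choose smooth functions $\beta_i:H\to[0,1]$ with compact support in $O\cap U_i$, for $i=0,1,2$, as follows. The function $\beta_0$ equals $1$ on an open neighbourhood $O'$ of $\Lambda$. For $i=1,2$ we take $\beta_i=h(|z-z_i|)\,h(|u-1/2|)$, where $h$ equals $1$ near $0$ and has small support. Note that $\beta_1,\beta_2$ are first integrals of $\zeta$. Let $\chi:\RR\to[0,1]$ be supported in $(-r,r)$ and equal to $1$ near $0$. With $\omega_0=1$, put
$$\beta(x,\theta)=\sum_{i=0}^2\beta_i(x)\,\chi\big(|\omega_i|(\theta-\tfrac12)\big).$$
This function takes values in $[0,1]$ and is supported in $O\times I$, where $v_r=0$.

\paragraph{II.b. The prescribed holonomy.---}
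For $q=(q_1,q_2)\in Q^2$ close to $(o_1,o_2)$, choose a field $A_q$ on $\Sigma$ which depends continuously on $q$ and equals $\frac\pi2J(p-q_i)$ near $q_i$, in the flow-box coordinates. We take it supported in two fixed disjoint closed balls around $o_1,o_2$ which avoid $o_0$. Let $k_q$ be the time-one map of the field
$$h_0(u)\,A_q+h_1(u)\,(z_2-z_1)\cdot\partial_z$$
on $H$. Here $h_0$ and $h_1$ have disjoint supports, and they equal $1$ for $|u|\leq1/8$ and $|u-1/2|\leq1/8$ respectively. Thus $k_q$ preserves $u$. It is the identity near $o_0$, the quarter turn about $q_i$ near $q_i$, and the translation by $z_2-z_1$ near $\{u=1/2\}$.

\paragraph{II.c. The fields $\xi_{k,\eta}$.---}
We apply lemma~\ref{l.plug} to the open $\eps_2$-ball around $\zeta_0$ and to $k_*=k_{(o_1,o_2)}$, with $\delta$ so small that $\delta(1+\|\beta\|)<\eps_2$. We get $\nu$ and $\cV$. For $k\in\cV$ and $0\leq\eta<1$, let
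$$\xi_{k,\eta}=\zeta_\theta+\big(v_r+\delta(1-\eta\beta)\big)\partial_\theta$$
outside $H\times[-r,r]$. Inside, we insert the field of lemma~\ref{l.plug}, \emph{with its holonomy chosen so that the return map of $\xi_{k,0}$ to $H\times\{\theta_-\}$ is $k$}. This only amounts to composing $k_*$ and $k$ in the lemma, on both sides, with fixed elements of $\Diff_0(H)$, which is allowed since $k_*$ is chosen after $\delta$ there.

All these fields satisfy $\|\xi_{k,\eta}-\xi\|\leq2\eps_2$. They are positively transverse to the levels of $\theta$. Outside $\{\beta>0\}$ their $\theta$-component is at least $\min(\delta,\min\nu)$, a constant independent of $k$ and $\eta$.

\paragraph{II.d. The return map.---}
An orbit segment crossing $H\times I$ will be called a \emph{passage}. Let $\Phi_\eta$ be the holonomy across $H\times I$; it does not depend on $k$. The return map of $\xi_{k,\eta}$ to $H\times\{\theta_-\}$ is
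$$R=k\circ P,\qquad\text{where }P=\Phi_0^{-1}\circ\Phi_\eta.$$

\begin{fact}
The map $P$ preserves $u$, and it is isotopic to the identity among the diffeomorphisms which preserve $u$.
\end{fact}

\begin{proof}
Consider the passage of $\xi_{k,\eta}$ starting at $x$, and the passage of $\xi_{k,0}$ with the same end point; the latter starts at $P(x)$. If one of them avoids $\{\beta>0\}$, they coincide and $P(x)=x$. Otherwise both lie in $U\times I$ by confinement, so $u$ is constant along both. The isotopy is obtained by varying $\eta$.
\end{proof}

We can compute $P$ where we need it. Put $T_0=2r/\delta$, and for $0\leq c\leq1$ put
$$\tau(c)=\frac1\delta\int_\RR\frac{\eta c\,\chi(\theta)}{1-\eta c\,\chi(\theta)}\,d\theta.$$
A passage in $(O\cap U_i)\times I$ along which $\beta_i$ is constant and equal to $c$ lasts $T_0+\tau(c)/|\omega_i|$. The number $\tau(1)$ increases continuously from $0$ to $\infty$ with $\eta$. Given $N$, \emph{we choose $\eta$ so that $\tau(1)=N$}. Then
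\begin{equation}\label{e.P0}
P(x)=\varphi^N(x)\qquad\text{if }\varphi^s(x)\in O'\text{ for all }0\leq s\leq N+T_0.
\end{equation}

Now let $|u(x)-1/2|\leq1/8$. If the passage from $x$ meets $\{\beta>0\}$, it stays in $U_1\times I$ or $U_2\times I$ by confinement. Then $\beta_i$ is constant and positive along it for $i=1$ or $2$, and it lies in $O\times I$. So, for such $x$,
\begin{equation}\label{e.P1}
P(x)=\begin{cases}\varphi^{\tau(\beta_i(x))/|\omega_i|}(x)&\text{if }\beta_i(x)>0,\ i=1,2,\\ x&\text{otherwise.}\end{cases}
\end{equation}

\subsection*{Step III: the new invariant sets}

\paragraph{III.a. Choice of $m$.---}
A point of $Q$ whose itinerary is defined from time $-m_0$ to time $m_0$ is $O(\lambda^{-m_0})$-close to $\Lambda$. So there are $m_0$ and $r'>0$ such that, for every such point $p$ and for $|y|,|u|\leq r'$, the points $\varphi^s(p,y,u)$ with $-1\leq s\leq2$ lie in $O'$. Let
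$$Q_m=o_0+\lambda^{-m}(Q-o_0).$$
This is the set of points whose itinerary shows $\alpha_0$ at the times $-m,\dots,m-1$. We fix $m>m_0+T_0+1$ so large, and $r'<1$ so small, that:
\begin{itemize}
\item[--] the set $\{p\in Q_m,\ |(y,s)|\leq r'\}$ lies in the flow-box chart at $o_0$, and avoids the two balls which support the fields $A_q$;
\item[--] $k_q\in\cV$ for $q_i=p((w^{(i)})^\infty)$, whenever $w^{(i)}$ begins and ends with $\alpha_i^m$.
\end{itemize}
Now let $N>4m$, $\cA'$, $w^{(1)}$ and $w^{(2)}$ be as in the proposition. We define $q$ as above and take $k=k_q$. We write $R_u\in\Diff(\Sigma)$ for the restriction of $R$ to the level $u$.

\paragraph{III.b. The level $u=0$.---}
The words $w\in\cA'$ begin and end with $\alpha_0^m$. So the maps $g_w$ form an affine system on the square $Q_m$, rescaled to $Q$, with expansion $\lambda^N$. The point with itinerary $\bw$ is $p(\overline\bw)$. A point of the strip $Q_m\cap g_w^{-1}(Q_m)$ has the itinerary $\alpha_0^m\,w\,\alpha_0^m$ from time $-m$. By the choice of $m$, formula \eqref{e.P0} applies. Since $k$ is the identity there, we get
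$$R(p,y,s,u)=(g_w(p),y,s,u)$$
for $p$ near this strip and $(y,s,u)$ small. This gives a box for $R_0$, over the alphabet $\cA'$.

The point $q_i$ belongs to $\Lambda$ and is fixed by $\varphi^N$, so \eqref{e.P0} applies near it too. There $R$ fixes $(y,s,u)$ and acts on $p-q_i$ by the matrix $JL^2$, where $L=\mathrm{diag}(\lambda^{N/2},\lambda^{-N/2})$. As $LJ=JL^{-1}$, we have
$$L\,(JL^2)\,L^{-1}=J.$$
So $R_0$ equals $J\times\Id$ in a chart centred at $q_i$. We have found the three charts required by (S2). Near the new strips and near the points $q_i$, the map $R_u$ does not depend on $u$ for $u$ close to $0$.

\paragraph{III.c. The level $u=1/2$.---}
For $u$ near $1/2$, formula \eqref{e.P1} and (N2) show that $R_u$ does not depend on $u$, and has the form
$$R_u(z,t)=\big(\rho\,T_1T_2(z),\ t+g(z)\big)$$
for some smooth real function $g$. Here $\rho$ is the translation by $z_2-z_1$. The map $T_1$ rotates $z$ about $z_1$ by the angle $\tau(h(|z-z_1|))$, and $T_2$ rotates $z$ about $z_2$ by the angle $-\tau(h(|z-z_2|))$. These two maps have disjoint supports, and $T_2=\rho T_1^{-1}\rho^{-1}$. Hence
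$$T_2\,(\rho T_1T_2)\,T_2^{-1}=T_2\rho T_1=\rho.$$
So $T_2\times\Id$ conjugates $R_u$ to the map $(z,t)\mapsto(\rho(z),t+g(T_2^{-1}z))$. The translation $\rho$ is Diophantine, so $g\circ T_2^{-1}$ is smoothly cohomologous to a constant. We obtain a diffeomorphism $\Theta$ of $\Sigma$, acting on $z$ by $T_2$, such that $\Theta R_u\Theta^{-1}$ is the translation by some vector $\varpi$.

Let $\Delta_1\subset F$ be an open ball around $z_1$ on which $h(|z-z_1|)=1$, and let $2c_1$ be its Haar measure. These do not depend on $N$, and $\Theta$ preserves $\Delta_1\times\TT$. We can find a rational vector $\varpi'$, arbitrarily close to $\varpi$, such that every orbit of the translation by $\varpi'$
\begin{itemize}
\item[--] visits $\Delta_1\times\TT$ with frequency at least $c_1$;
\item[--] meets, for each $j$, the image under $\Theta$ of $B_j^*\cap\{u=1/2,\,\theta=\theta_-\}$.
\end{itemize}
Indeed the sets in the second item have non-empty interior. So both properties hold on a neighbourhood of any uniquely ergodic translation, and these translations are dense.

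We replace $\varpi$ by $\varpi+h_2(u)(\varpi'-\varpi)$, where $h_2$ is a bump function with small support which equals $1$ near $u=1/2$. This changes $R$, and therefore $k=RP^{-1}$, only near the level $u=1/2$, and by an arbitrarily small amount. We take $\varpi'$ so close to $\varpi$ that the new $k$ still belongs to $\cV$, and we keep the names $k$ and $R$. Now, for $u$ near $1/2$, the map $R_u$ is independent of $u$ and conjugate to a translation of finite order.

\subsection*{Step IV: the new scaffold}

\paragraph{IV.a. Coordinates and drift.---}
By II.b, II.d and III.c, there is a smooth isotopy $(E_{s,u})_{0\leq s\leq1}$ from $\Id$ to $R_u$, depending smoothly on $u\in\TT$. Let $u\mapsto\bar u$ be a smooth map of $\TT$, uniformly close to the identity, which equals $0$ near $0$ and $1/2$ near $1/2$. Follow first the path $E_{s,\bar u}$, then the path $R_{\bar u+s(u-\bar u)}$. After reparametrisation this is a smooth isotopy $(R_{s,u})$ from $\Id$ to $R_u$, stationary near its ends. It does not depend on $u$ for $u$ near $1/2$. For $u$ near $0$, it does not depend on $u$ near the new strips and the points $q_i$.

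Start from $(x,u,\theta_-)\in\Sigma\times\TT\times\{\theta_-\}$, and follow $\xi_{k,\eta}$ until $\theta$ has increased by $s\in[0,1]$. To the point reached we give the coordinates
$$\big(R_{s,u}(x),\ t'=s,\ \theta'=u+\tfrac12\big)\in\Sigma\times\TT\times\TT.$$
This is a diffeomorphism from $W$ to $H'\times\TT$, where $H'=\Sigma\times\TT$. In these coordinates $\xi_{k,\eta}$ is, up to a positive factor, a family $\zeta'_{\theta'}$ of fields on $H'$ with $dt'=1$. By step III and the choice of the isotopy, it satisfies (S1) and (S2). We put
$$\xi'=\zeta'_{\theta'}+v'\partial_{\theta'},$$
where $v'$ satisfies (S4) and is so small that $\xi'\in\cU$. The orbits of $K'\cup S'$ are orbits of $\xi_{k,\eta}$. So we may use this field to check (S3) and the five items.

\paragraph{IV.b. Homology and lengths.---}
The restriction of $k$ to the level $u=0$ is supported in two disjoint balls. So it sends any path joining two of its fixed points to a homotopic path. Consequently the closed orbits of $\xi_{k,0}$ through these fixed points all have the same class $\mathfrak c\in H_1(W,\ZZ)$. The point $o_0$ is always one of them, and $\xi_{k,0}$ depends continuously on $k$. So, provided $\cV$ was taken small enough in II.c, the class $\mathfrak c$ is the one obtained for $k=k_*$. We put $C=\int_{\mathfrak c}d\ell$. It does not depend on $N$ or on the words.

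Let $w=a_0\dots a_{N-1}$ be an element of $\cA'$ or one of the $w^{(i)}$. The point $x=p(w^\infty)$ is fixed by $k$ and by $\varphi^N$. Since the strips are connected and $Q$ is contractible, the loop $(\varphi^s(x))_{0\leq s\leq N}$ has class $[a_0]+\dots+[a_{N-1}]$. The closed orbits of $\xi_{k,\eta}$ and $\xi_{k,0}$ through $(x,\theta_-)$ differ only in their passages, which follow $\varphi^s(x)$ for the times $N+T_0$ and $T_0$ respectively. So the first of these orbits has class
$$[a_0]+\dots+[a_{N-1}]+\mathfrak c.$$
All our words have $N$ letters, so these classes lie on an affine line. The words $w^{(1)}$ and $w^{(2)}$ give the same class. The inclusion of $H'$ in $W$ is injective in homology, so (S3) holds and $\xi'$ is a scaffold. Integrating $d\ell$ gives item 1. It also shows that $\gamma'_i\cap M$ has period $|w^{(i)}|+C$.

\paragraph{IV.c. Shadowing.---}
The square of the new box is $Q_m\times\{\theta_-\}$. We define $\tilde\ell'$ on it by continuing $\tilde\ell$ along the segments $\{x\}\times I$. Let $\bw\in(\cA')^\ZZ$ and $x=p(\overline\bw)$. For $0\leq T\leq N$, the $\xi_{k,\eta}$-orbit of $(x,\theta_-)$ and the $\xi$-orbit of $(x,1/2)$ are both in the segment $\{\varphi^T(x)\}\times I$ at time $T$. So they are $\eps_3$-close, and so are the values of the lifts of $\ell$ along them. In other words, their positions are $\pi'(\bw,s')$ and $\pi(\overline\bw,s)$ with $|s-s'|<\eps_3$. Therefore
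$$\dist(\pi'(\bw,s),\pi(\overline\bw,s))<(1+V)\eps_3=\eps/2.$$
As $T$ runs over $[0,N]$, the parameter $s$ covers $[\max|\tilde\ell|,\ |w_0|-\max|\tilde\ell|]$. This is item 2.

The same argument applies to $x=q_i$. Apart from a number of points bounded independently of $N$, it matches the points of $\gamma'_i\cap M$ with the points $\pi((w^{(i)})^\infty,s)$, $0\leq s<|w^{(i)}|$, within $\eps/2$. Since $|w^{(i)}|\geq N$, item 3 holds for large $N$.

\paragraph{IV.d. The orbits of $S'$.---}
These are the orbits through $\{u=1/2,\,\theta=\theta_-\}$, and they are closed. By II.c and II.d, each turn of such an orbit around the $\theta$-circle consists of at most one passage contained in $O\times I$, and of one arc whose duration is bounded independently of $N$. So each turn meets $M$ outside $O\times I$ a bounded number of times.

On the other hand, by III.c, a proportion at least $c_1$ of the turns start in $\Delta_1\times\TT$. The passage of such a turn lies in $O\times I$ and lasts more than $\tau(1)/\omega_1=N/\omega_1$. As $d\ell(\xi_{k,\eta})$ is bounded from below, the number of its intersections with $M$ tends to infinity with $N$. Hence, for $N$ larger than some $N_0$ which does not depend on the words, every $f_{\xi'}$-invariant measure carried by $S'$ gives mass at least $1-\eps_1$ to $O\times I$. Item 4 now follows from (U2).

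Finally, every orbit of $S'$ meets every $B_j^*$ by III.c, hence every $B_j$ by (U1). Every orbit of $\xi_{k,\eta}$ crosses the level $S=\{\theta=0\}$; in particular the orbits of $K'$ do. This is item 5. The proposition is proved, and with it theorems~\ref{t.JK} and~\ref{t.subshift}.

\begin{thebibliography}{99}

\bibitem{AnoKat}
Anosov, Dmitri and Katok, Anatole. New examples in smooth ergodic theory. Ergodic diffeomorphisms. \textit{Trans. Moscow Math. Soc.} \textbf{23} (1970), 1--35.

\bibitem{BCL07}
B\'eguin, Fran\c cois; Crovisier, Sylvain and Le~Roux, Fr\'ed\'eric. Construction of curious minimal uniquely ergodic homeomorphisms on manifolds: the Denjoy-Rees technique. \textit{Ann. Sci. \'Ecole Norm. Sup.} \textbf{40} (2007), 251--308.

\bibitem{BCL}
B\'eguin, Fran\c cois; Crovisier, Sylvain and Le~Roux, Fr\'ed\'eric. Realisation of measured dynamics as uniquely ergodic minimal homeomorphisms on manifolds. arXiv:0807.3260.

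\bibitem{BGH}
Berger, Pierre; Gourmelon, Nicolaz and Helfter, Mathieu. Every diffeomorphism is a total renormalization of a close to identity map. \textit{Invent. Math.} (2025). arXiv:2210.09064.

\bibitem{Bochi}
Bochi, Jairo. Genericity of zero Lyapunov exponents. \textit{Ergod. Th. Dyn. Sys.} \textbf{22} (2002), 1667--1696.

\bibitem{DGS}
Denker, Manfred; Grillenberger, Christian and Sigmund, Karl. \textit{Ergodic theory on compact spaces.} Lecture Notes in Mathematics \textbf{527}, Springer (1976).

\bibitem{DowSer}
Downarowicz, Tomasz and Serafin, Jacek. Possible entropy functions. \textit{Israel J. Math.} \textbf{135} (2003), 221--250.

\bibitem{FatHer}
Fathi, Albert and Herman, Michel. Existence de diff\'eomorphismes minimaux. \textit{Ast\'erisque} \textbf{49} (1977), 37--59.

\bibitem{FayKat}
Fayad, Bassam and Katok, Anatole. Constructions in elliptic dynamics. \textit{Ergod. Th. Dyn. Sys.} \textbf{24} (2004), 1477--1520.

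\bibitem{Herman}
Herman, Michel. Construction d'un diff\'eomorphisme minimal d'entropie topologique non nulle. \textit{Ergod. Th. Dyn. Sys.} \textbf{1} (1981), 65--76.

\bibitem{Jewett}
Jewett, Robert I. The prevalence of uniquely ergodic systems. \textit{J. Math. Mech.} \textbf{19} (1969/1970), 717--729.

\bibitem{Katok}
Katok, Anatole. Lyapunov exponents, entropy and periodic orbits for diffeomorphisms. \textit{Publ. Math. IH\'ES} \textbf{51} (1980), 137--173.

\bibitem{Katok08}
Katok, Anatole. Is chaos compatible with uniform distribution (preliminary report). Abstract, conference in honour of M.~Misiurewicz, B\c edlewo (2008).

\bibitem{Kechris}
Kechris, Alexander S. \textit{Classical descriptive set theory.} Graduate Texts in Mathematics \textbf{156}, Springer (1995).

\bibitem{Krieger}
Krieger, Wolfgang. On unique ergodicity. \textit{Proc. Sixth Berkeley Symposium on Mathematical Statistics and Probability}, Vol.~II, 327--346, Univ. California Press (1972).

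\bibitem{LinTian}
Lin, Wanshan and Tian, Xueting. Realizing prescribed entropy functions by smooth diffeomorphisms of closed manifolds of dimension at least three. arXiv:2608.15825.

\bibitem{Newhouse}
Newhouse, Sheldon. Continuity properties of entropy. \textit{Ann. of Math.} \textbf{129} (1989), 215--235.

\bibitem{OpenAI}
OpenAI. A zero-entropy system without a smooth positive-volume model. Preprint, github.com/openai/math (2026).

\bibitem{Palais}
Palais, Richard S. Local triviality of the restriction map for embeddings. \textit{Comment. Math. Helv.} \textbf{34} (1960), 305--312.

\bibitem{Wilson}
Wilson, F. Wesley. On the minimal sets of non-singular vector fields. \textit{Ann. of Math.} \textbf{84} (1966), 529--536.

\end{thebibliography}
\end{document}
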